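\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate,eucal}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{chunk}[equation]{}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\Coloc}{\operatorname{Coloc}}
\newcommand{\ColocH}{\operatorname{Coloc}^{\mathrm{Hom}}}
\newcommand{\cosupp}{\operatorname{cosupp}}
\newcommand{\cosupph}{\operatorname{cosupp}^{\mathrm h}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fHom}{\operatorname{\mathcal{H}\!\!\;\mathit{om}}}
\newcommand{\KProj}[1]{\mathbf{K}(\operatorname{Proj} #1)}
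\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\LocT}{\operatorname{Loc}^{\otimes}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\rmod}{\operatorname{mod}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Spch}{\operatorname{Spc}^{\mathrm h}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\supph}{\operatorname{supp}^{\mathrm h}}
\newcommand{\Tc}{\mathcal{T}^{\mathrm c}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\gam}{\varGamma}
\newcommand{\lam}{\varLambda}

\title{Stratification implies costratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a rigidly compactly generated tensor-triangulated category, a classification of the localising tensor ideals by support is shown to entail a classification of the Hom closed colocalising subcategories by cosupport. This holds for support defined by a ring action, by the Balmer spectrum, or by the homological spectrum. It requires no model and no large cardinal axiom. In the homological setting both classifications hold precisely when support and cosupport detect the zero object. One consequence is a fibrewise criterion for colocalising subcategories, which applies to representations of finite group schemes over regular rings.
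\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Neeman proved two classification theorems for the derived category of a commutative noetherian ring: its localising subcategories~\cite{Ne92} and its colocalising subcategories~\cite{Ne11} are both parameterised by the subsets of the spectrum. Benson, Iyengar, and Krause~\cite{BIK11,BIK12} turned these statements into properties that a tensor-triangulated category may or may not have, called \emph{stratification} and \emph{costratification}. Both hold for the stable module category of a finite group, and of a finite group scheme over a field~\cite{BIKP18}. For group representations over a regular ring, stratification was obtained fibre by fibre in~\cite{BIKP22}. That work was extended to all noetherian coefficients, and supplemented by costratification, in~\cite{BBIKP}. In each of these cases the second classification needed an argument of its own. The purpose of this paper is to show that it always follows from the first.

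Let $\cat T$ be a rigidly compactly generated tensor-triangulated category, with unit $\one$ and function objects $\fHom(-,-)$. A \emph{coideal} of $\cat T$ is a colocalising subcategory that is stable under $\fHom(X,-)$ for every object $X$. Given a theory of support, $\cat T$ is stratified when support sets up a bijection between the localising tensor ideals and the subsets of the underlying space. It is costratified when cosupport does the same for the coideals.

Costratification implies stratification. This was proved in~\cite{BIK12} for support defined by a ring action, and by Barthel, Castellana, Heard, and Sanders~\cite{BCHS} for support defined by the Balmer spectrum. The converse was left open. The difficulty is that a localising subcategory generated by a set is determined by its orthogonal, whereas the dual statement is not available. Our main result settles the question.

\begin{theorem}
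\label{ith:main}
Let $\cat T$ be a rigidly compactly generated tensor-triangulated category. Let support and cosupport be defined either by the action of a graded-commutative noetherian ring $R\to\End^*_{\cat T}(\one)$, or by the Balmer spectrum of the compact objects, assumed to be weakly noetherian. Then $\cat T$ is stratified if and only if it is costratified.

When this holds, $\cat L\mapsto\cat L^\perp$ is a bijection between the localising tensor ideals and the coideals of $\cat T$, and each coideal is generated by one pure-injective object.
\end{theorem}

This is proved in Section~\ref{se:stratification}, one point of the spectrum at a time. Earlier proofs of costratification make use of residue fields or substitutes for them, as in~\cite{Ne11,BIKP18,AJL}, or they descend it from categories where it is already known, as in the bootstrap theorem of~\cite{BCHS}. For categories with combinatorial models, and under Vop\v{e}nka's principle, the bijection $\cat L\mapsto\cat L^\perp$ is due to Casacuberta, Guti\'errez, and Rosick\'y~\cite{CGR}. Theorem~\ref{ith:main} needs neither assumption.

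The proof has two ingredients, and both are valid whether or not $\cat T$ is stratified. The first concerns the pure-injective objects $E_\fb$ that Balmer, Krause, and Stevenson~\cite{BKS,Ba20a} attach to the points $\fb$ of the homological spectrum $\Spch(\Tc)$. These are only weak rings, and little is known about their modules. Nevertheless they have the property of residue fields that matters for classification. We write $\LocT(X)$ and $\ColocH(X)$ for the localising tensor ideal and the coideal generated by $X$.

\begin{theorem}
\label{ith:residue}
For each $\fb$ in $\Spch(\Tc)$ and each object $X$ in $\cat T$ one has
\begin{align*}
\fHom(E_\fb,X)\ne 0 &\iff E_\fb\in\ColocH(X)\,,\\
\fHom(X,E_\fb)\ne 0 &\iff E_\fb\in\LocT(X)\,.
\end{align*}
\end{theorem}

This puts pure-injective objects into a given coideal. The second ingredient says what such objects generate. It does not involve the tensor product.

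\begin{theorem}
\label{ith:pure}
Let $\cat E$ be a class of pure-injective objects in a compactly generated triangulated category. The smallest colocalising subcategory containing $\cat E$ is $({}^\perp\cat E)^\perp$.
\end{theorem}

The two conditions on the left in Theorem~\ref{ith:residue} define the homological cosupport of Barthel, Heard, Sanders, and Zou~\cite{BHSZ} and the homological support of Balmer~\cite{Ba20b}. For these notions no hypothesis on the spectrum is needed, and one gets more than an equivalence of two classifications.

\begin{theorem}
\label{ith:homological}
For a rigidly compactly generated tensor-triangulated category $\cat T$ the following conditions are equivalent.
\begin{enumerate}[\quad\rm(1)]
\item Homological support induces a bijection between the localising tensor ideals of $\cat T$ and the subsets of $\Spch(\Tc)$.
\item Homological cosupport induces a bijection between the coideals of $\cat T$ and the subsets of $\Spch(\Tc)$.
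\item Each nonzero object has nonempty homological support and nonempty homological cosupport.
\item Each object $X$ is in $\LocT(X\otimes E_\fb\mid \fb\in\supph X)$.
\end{enumerate}
\end{theorem}

Condition (1) is the homological stratification of~\cite{BHSZ}. It is characterised there by the local-to-global principle (4) together with the minimality of each $\LocT(E_\fb)$. The theorem shows that minimality is then automatic. For the relation of the detection properties in (3) to Bousfield classes, see~\cite{BCHSZ}.

In Section~\ref{se:fibres} we return to the change of coefficients and deduce a fibrewise criterion for membership in a coideal, dual to the one in~\cite{BIKP22}. We also discuss some examples. There is a notion of stratification for triangulated categories without a tensor product. Whether it implies costratification is not decided here; see~\ref{ch:no-tensor}.

\section{Colocalising subcategories and pure-injective objects}
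\label{se:pure}

In this section $\cat T$ is any compactly generated triangulated category, and $\Tc$ is its subcategory of compact objects. For a class of objects $\cat X$ we write $\cat X^\perp$ for the objects that receive no nonzero map from a suspension of an object in $\cat X$, and define ${}^\perp\cat X$ dually. The localising and the colocalising subcategory generated by $\cat X$ are denoted $\Loc(\cat X)$ and $\Coloc(\cat X)$. Both are closed under direct summands. When $\cat X$ is a set, Bousfield localisation yields
\begin{equation}
\label{eq:bousfield}
\Loc(\cat X)={}^\perp(\cat X^\perp)\,;
\end{equation}
see \cite[\S\S4.9, 7.2]{Kr10}. Theorem~\ref{ith:pure} is the dual statement for pure-injective objects. Its proof is at the end of the section.

\subsection*{Purity}
Let $\Mod\Tc$ be the Grothendieck category of additive contravariant functors from $\Tc$ to abelian groups. The restricted Yoneda functor
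\[
\cat T\lra\Mod\Tc\,,\qquad X\longmapsto \hat X=\Hom_{\cat T}(-,X)|_{\Tc}
\]
is homological, preserves coproducts, and reflects isomorphisms. A map $f$ is a \emph{pure monomorphism} if $\hat f$ is a monomorphism, and a \emph{phantom} if $\hat f=0$. An object $E$ is \emph{pure-injective} if each pure monomorphism $E\to X$ splits. By \cite[Theorem~1.8]{Kr00} this holds if and only if $\hat E$ is injective, and if and only if each phantom $X\to E$ is zero. In that case the map
\begin{equation}
\label{eq:pure-injective}
\Hom_{\cat T}(X,E)\lra\Hom(\hat X,\hat E)
\end{equation}
is bijective for each $X$ in $\cat T$.

\subsection*{Null maps}
Fix a colocalising subcategory $\cat C$ of $\cat T$. A map $f\colon A\to X$ is \emph{$\cat C$-null} if $gf=0$ for each map $g\colon X\to Z$ with $Z$ in $\cat C$. We do not know at this stage that $X$ has a reflection in $\cat C$. The two lemmas below serve as a substitute.

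\begin{lemma}
\label{le:approximation}
For each object $X$ and each set of objects $\cat S$ there is a map $g\colon X\to Z$, with $Z$ in $\cat C$, such that any map $f\colon A\to X$ with $A\in\cat S$ and $gf=0$ is $\cat C$-null.
\end{lemma}

\begin{proof}
The maps $f\colon A\to X$ with $A\in\cat S$ that are not $\cat C$-null form a set. For each of them choose $g_f\colon X\to Z_f$ with $Z_f$ in $\cat C$ and $g_ff\ne0$. Let $g\colon X\to\prod_fZ_f$ be the map with components $g_f$.
\end{proof}

\begin{lemma}
\label{le:lifting}
Let $F\xrightarrow{\phi} X\to Z\to$ be an exact triangle with $Z$ in $\cat C$. Each $\cat C$-null map $f\colon A\to X$ is of the form $\phi f'$ for some $\cat C$-null map $f'\colon A\to F$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:approximation} to $F$ and the set $\{A\}$. This gives an exact triangle
\[
F'\xrightarrow{\ \psi\ }F\xrightarrow{\ g'\ }Z'\lra
\]
with $Z'$ in $\cat C$ such that each map $A\to F$ annihilated by $g'$ is $\cat C$-null. By the octahedral axiom the cone of $\phi\psi$ is an extension of $Z$ by $Z'$, so it is in $\cat C$. Since $f$ is $\cat C$-null, one has $f=\phi\psi h$ for some $h\colon A\to F'$. The map $f'=\psi h$ satisfies $g'f'=0$, so it is $\cat C$-null.
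\end{proof}

The next result is the heart of the matter. Pure-injectivity is used to factor a null map through an object taken from a set that is fixed in advance.

\begin{proposition}
\label{pr:pure-mono}
Let $\cat E$ be a class of pure-injective objects in $\cat C$. Each object $Y$ in $({}^\perp\cat E)^\perp$ admits a pure monomorphism $Y\to Z$ with $Z$ in $\cat C$.
\end{proposition}

\begin{proof}
We can assume that $\cat E$ is closed under all suspensions. Let $\cat S_0$ be a set of representatives for the compact objects. Given an object $A$ and a subfunctor $K\subseteq\hat A$, choose an exact triangle
\[
\coprod_{C\in\cat S_0}\ \coprod_{c\in K(C)} C\lra A\lra A/K\lra
\]
where the first map has components $c$. A map $f\colon A\to F$ factors through $A\to A/K$ if and only if $\hat f$ vanishes on $K$. Let $\cat S_{n+1}$ consist of the objects $A/K$ with $A\in\cat S_n$ and $K\subseteq \hat A$. The union $\cat S$ of the $\cat S_n$ is a set. Let $g\colon Y\to Z$ be the map provided by Lemma~\ref{le:approximation} for $\cat S$, and complete it to an exact triangle
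\[
F\xrightarrow{\ \phi\ }Y\xrightarrow{\ g\ }Z\lra
\]
We claim that $g$ is a pure monomorphism. Thus let $f_0\colon A_0\to Y$ be a map with $A_0\in\cat S_0$ and $gf_0=0$. It is $\cat C$-null, and we have to show that it is zero.

Suppose a $\cat C$-null map $f_n\colon A_n\to Y$ with $A_n\in\cat S_n$ is given. By Lemma~\ref{le:lifting} one has $f_n=\phi f_n'$ where $f'_n\colon A_n\to F$ is $\cat C$-null. Let $K$ be the kernel of $\hat f'_n$ and set $A_{n+1}=A_n/K$. Then $f_n'$ factors as
\[
A_n\xrightarrow{\ a_n\ }A_{n+1}\xrightarrow{\ f_n''\ }F\,.
\]
The map $f_{n+1}=\phi f_n''$ satisfies $f_{n+1}a_n=f_n$. It also satisfies $gf_{n+1}=0$, so it is $\cat C$-null by the choice of $g$. Hence the construction can be repeated.

Next we verify that $ba_n=0$ for each map $b\colon A_{n+1}\to E$ with $E\in\cat E$. The map $\hat b\hat a_n$ vanishes on $K$, so it factors through $\hat A_n/K$, which is a subfunctor of $\hat F$. As $\hat E$ is injective, the bijection \eqref{eq:pure-injective} yields a map $b'\colon F\to E$ with $ba_n=b'f'_n$. This composite is zero because $f_n'$ is $\cat C$-null and $E$ is in $\cat C$.

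Let $X$ be the homotopy colimit of the sequence $A_0\to A_1\to\cdots$. For each $E$ in $\cat E$ all maps in the tower $\Hom_{\cat T}(A_n,E)$ are zero, so $X$ is in ${}^\perp\cat E$ by the Milnor sequence. Therefore $\Hom_{\cat T}(X,Y)=0$. On the other hand, the maps $f_n$ are compatible, so $f_0$ factors through $X$. Thus $f_0=0$.
\end{proof}

What remains is the usual tower of phantom maps; compare \cite{Kr02}.

\begin{proof}[Proof of Theorem~\ref{ith:pure}]
Set $\cat C=\Coloc(\cat E)$. Evidently $\cat C\subseteq({}^\perp\cat E)^\perp$. Fix $Y$ in the latter category. Repeated application of Proposition~\ref{pr:pure-mono} gives a tower
\[
\cdots\lra F_2\lra F_1\lra F_0=Y
\]
in $({}^\perp\cat E)^\perp$ in which each map is a phantom whose cone is in $\cat C$. Let $Z_n$ be the cone of $F_n\to Y$. The octahedral axiom shows that $Z_n$ is in $\cat C$. It also provides maps $Z_{n+1}\to Z_n$ compatible with the exact triangles $F_n\to Y\to Z_n\to\Sigma F_n$. For $C$ compact and $n\ge1$ one gets a tower of exact sequences
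\[
0\lra\Hom_{\cat T}(C,Y)\lra\Hom_{\cat T}(C,Z_n)\lra\Hom_{\cat T}(C,\Sigma F_n)\lra0
\]
in which the transition maps on the right are zero. So the tower in the middle has limit $\Hom_{\cat T}(C,Y)$ and vanishing $\lim^1$. Choose a map from $Y$ to the homotopy limit of the $Z_n$ that lifts the maps $Y\to Z_n$. By the Milnor sequence it becomes an isomorphism in $\Mod\Tc$, so it is an isomorphism. Hence $Y$ is in $\cat C$.
\end{proof}

\begin{example}
The Brown--Comenetz dual of a spectrum $A$ is pure-injective, and its left orthogonal consists of the $A$-acyclic spectra. So it generates the $A$-local spectra as a colocalising subcategory. This is in the spirit of the transfinite tower of Dror and Dwyer~\cite{DD} for the homology localisation of a space.
\end{example}

\section{Homological residue fields}
\label{se:residue}

From now on $\cat T$ is a rigidly compactly generated tensor-triangulated category. Thus $\otimes$ is symmetric and preserves coproducts, and the compact objects are precisely the rigid ones. As usual, $\otimes$ and $\fHom$ are exact in each variable. In this section we prove Theorems~\ref{ith:residue} and~\ref{ith:homological}.

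\subsection*{Orthogonality}
Consider the condition $\fHom(X,Y)=0$. For fixed $Y$ it defines a localising tensor ideal, and for fixed $X$ it defines a coideal. Thus each implication from (1) to (2) in the next lemma is clear.

\begin{lemma}
\label{le:orthogonal}
Let $\cat X$ be a set of objects. For any object $X$ the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $X$ is in $\LocT(\cat X)$;
\item $\fHom(X,Y)=0$ for each $Y$ with $\fHom(\cat X,Y)=0$.
\end{enumerate}
Let $\cat E$ be a class of pure-injective objects. For any object $Y$ the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $Y$ is in $\ColocH(\cat E)$;
\item $\fHom(X,Y)=0$ for each $X$ with $\fHom(X,\cat E)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part apply \eqref{eq:bousfield} to the objects $C\otimes X'$ with $C$ compact and $X'$ in $\cat X$. For the second, let $\cat E'$ consist of the objects $\fHom(C,E)$ with $C$ compact and $E$ in $\cat E$. These are pure-injective, since the tensor product of a phantom with a rigid object is a phantom. The class ${}^\perp\cat E'$ consists of the objects $X$ with $\fHom(X,\cat E)=0$. So (2) implies that $Y$ is in $({}^\perp\cat E')^\perp$. By Theorem~\ref{ith:pure} this category equals $\Coloc(\cat E')$, which is contained in $\ColocH(\cat E)$.
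\end{proof}

\subsection*{The homological spectrum}
The facts recalled here are from \cite[\S\S2, 3, and Appendix~A]{BKS}; see also \cite[\S2]{Ba20b}. The tensor product of $\Tc$ extends to one on $\Mod\Tc$ that preserves colimits. The functor $X\mapsto\hat X$ is monoidal, and $-\otimes\hat X$ is exact for each $X$ in $\cat T$. The finitely presented functors form an abelian subcategory $\rmod\Tc$. A \emph{homological prime} is a maximal proper Serre tensor ideal $\fb$ of $\rmod\Tc$, and $\Spch(\Tc)$ is the set of these.

Fix such a prime. Let $\langle\fb\rangle$ be the localising subcategory of $\Mod\Tc$ that it generates, and write $\bar X$ for the image of $\hat X$ in the Grothendieck category $(\Mod\Tc)/\langle\fb\rangle$. There is a nonzero pure-injective object $E_\fb$ and a map $\eta\colon\one\to E_\fb$ with the following properties:
\begin{enumerate}[\quad\rm(a)]
\item the map $\bar\eta\colon\bar\one\to\bar E_\fb$ is an injective envelope;
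\item the map $\Hom_{\cat T}(X,E_\fb)\to\Hom(\bar X,\bar E_\fb)$ is bijective for each $X$ in $\cat T$;
\item $M\otimes\hat E_\fb=0$ for each $M$ in $\langle\fb\rangle$.
\end{enumerate}
The \emph{homological support} and the \emph{homological cosupport} of an object $X$ are
\[
\supph X=\{\fb\mid\fHom(X,E_\fb)\ne0\}\quad\text{and}\quad
\cosupph X=\{\fb\mid\fHom(E_\fb,X)\ne0\}\,.
\]
For a class of objects one takes the union over its members.

\subsection*{Weak modules}
Let $a\colon\one\to A$ be a map in $\cat T$. We call $W$ a \emph{weak $A$-module} if $a\otimes W\colon W\to A\otimes W$ is a split monomorphism. Following \cite{Ba20b}, $A$ is a \emph{weak ring} if it is a weak module over itself. Any object $W$ is a weak module over $\fHom(W,W)$, a retraction being given by evaluation. Set
\[
\ann W=\{M\in\rmod\Tc\mid M\otimes\hat W=0\}\,.
\]
Since $-\otimes\hat W$ is exact, this is a Serre tensor ideal. It is proper when $W\neq0$.

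The next two lemmas are close to arguments in \cite{BKS,Ba20b}. We include the proofs.

\begin{lemma}
\label{le:unit}
If $a\colon\one\to A$ admits a weak module $W$ with $\ann W\subseteq\fb$, then $\bar a$ is a monomorphism. In particular, a nonzero weak ring has nonempty homological support.
\end{lemma}

\begin{proof}
The kernel of $\hat a$ is the sum of the images of the maps $\hat c$, where $c\colon C\to\one$ runs through the maps with $C$ compact and $ac=0$. For such a map one has $c\otimes W=0$, because $a\otimes W$ is a split monomorphism. The image of $\hat c$ is finitely presented, and the exactness of $-\otimes\hat W$ shows that it is in $\ann W$. So the kernel of $\hat a$ is in $\langle\fb\rangle$, and $\bar a$ is a monomorphism.

If $A$ is a nonzero weak ring, Zorn's lemma gives a homological prime $\fb\supseteq\ann A$. Then $\bar\eta$ extends along $\bar a$, and (b) yields a nonzero map $A\to E_\fb$.
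\end{proof}

\begin{lemma}
\label{le:modules}
Let $\fb$ be a homological prime.
\begin{enumerate}[\quad\rm(1)]
\item For each object $Y$, both $\fHom(E_\fb,Y)$ and $\fHom(Y,E_\fb)$ are weak $E_\fb$-modules.
\item Each nonzero weak $E_\fb$-module $W$ satisfies $\ann W=\fb$.
\item One has $\supph E_\fb=\{\fb\}=\cosupph E_\fb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $E=E_\fb$.

(1) The kernel of $\hat\eta$ is in $\langle\fb\rangle$ by (a). Hence $\eta\otimes E$ is a pure monomorphism by (c), and it has a retraction $\mu\colon E\otimes E\to E$. The required retractions are adjoint to the maps
\begin{gather*}
E\otimes\fHom(E,Y)\otimes E\cong \fHom(E,Y)\otimes E\otimes E\xrightarrow{\ 1\otimes\mu\ }\fHom(E,Y)\otimes E\lra Y\,,\\
E\otimes\fHom(Y,E)\otimes Y\lra E\otimes E\xrightarrow{\ \mu\ }E\,,
\end{gather*}
where the unlabelled arrows are given by evaluation.

(2) Since $\hat W$ is a direct summand of $\hat E\otimes\hat W$, property (c) gives $\fb\subseteq\ann W$. Equality holds because $\fb$ is maximal.

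(3) The object $\fHom(E_\fb,E_{\fb'})$ is a weak module over both $E_\fb$ and $E_{\fb'}$. By (2) it is zero when $\fb\ne\fb'$. It is clearly nonzero when $\fb=\fb'$.
\end{proof}

A nonzero vector space has the ground field as a direct summand. A weak $E_\fb$-module need not have $E_\fb$ as a direct summand, but its endomorphism object does. This suffices, for coideals are stable under the formation of endomorphism objects.

\begin{proposition}
\label{pr:summand}
If $W$ is a nonzero weak $E_\fb$-module, then $E_\fb$ is a direct summand of $\fHom(W,W)$.
\end{proposition}

\begin{proof}
Let $w\colon\one\to\fHom(W,W)$ be adjoint to the identity of $W$. A retraction of $\eta\otimes W$ is adjoint to a map
\[
\alpha\colon E_\fb\lra\fHom(W,W)\qquad\text{with}\qquad\alpha\eta=w\,.
\]
By Lemma~\ref{le:modules} one has $\ann W=\fb$, so $\bar w$ is a monomorphism by Lemma~\ref{le:unit}. Since $\bar\eta$ is an essential monomorphism, $\bar\alpha$ is a monomorphism as well. It splits because $\bar E_\fb$ is injective. By (b) the retraction is of the form $\bar\beta$ for a map $\beta\colon\fHom(W,W)\to E_\fb$. Another application of (b) shows that $\beta\alpha$ is the identity.
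\end{proof}

\begin{proof}[Proof of Theorem~\ref{ith:residue}]
The implications from right to left hold because $\fHom(E_\fb,E_\fb)$ is not zero.

Suppose $W=\fHom(E_\fb,X)$ is nonzero. It is a weak $E_\fb$-module, by Lemma~\ref{le:modules}. The coideal $\ColocH(X)$ contains $W$, and hence also $\fHom(W,W)$. So it contains $E_\fb$, by Proposition~\ref{pr:summand}.

Suppose $\fHom(X,E_\fb)\ne0$, and let $Y$ be an object with $\fHom(X,Y)=0$. Then $\fHom(X,-)$ vanishes on $\ColocH(Y)$, so this coideal does not contain $E_\fb$. By what was just proved, $\fHom(E_\fb,Y)=0$. Thus $E_\fb$ is in $\LocT(X)$, by Lemma~\ref{le:orthogonal}.
\end{proof}

\subsection*{Homological stratification}
Passing to the localising tensor ideal generated by a class does not change its homological support. Passing to the coideal does not change its homological cosupport. Thus, by Lemma~\ref{le:modules}, for each subset $U$ of $\Spch(\Tc)$ one has
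\begin{equation}
\label{eq:realisation}
\supph\LocT(E_\fb\mid\fb\in U)=U=\cosupph\ColocH(E_\fb\mid\fb\in U)\,.
\end{equation}
Moreover, Lemma~\ref{le:orthogonal} shows that $\one$ is in $\LocT(E_\fb\mid\fb\in\Spch(\Tc))$ if and only if each nonzero object has nonempty homological cosupport.

\begin{proof}[Proof of Theorem~\ref{ith:homological}]
(3)$\Rightarrow$(4) First we verify that
\begin{equation}
\label{eq:vanishing}
X\otimes E_\fb=0\quad\text{for each }\fb\notin\supph X\,.
\end{equation}
Indeed, the object $\fHom(X\otimes E_\fb,E_{\fb'})$ is isomorphic both to $\fHom(X,\fHom(E_\fb,E_{\fb'}))$ and to $\fHom(E_\fb,\fHom(X,E_{\fb'}))$. The former is zero for $\fb'\ne\fb$ and the latter for $\fb'=\fb$. So $X\otimes E_\fb$ has empty support, and it is zero by (3). Now $\one$ is in the localising tensor ideal generated by all the $E_\fb$, and tensoring with $X$ gives (4).

(4)$\Rightarrow$(1) Condition (4) and Theorem~\ref{ith:residue} yield
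\[
\LocT(X)=\LocT(E_\fb\mid\fb\in\supph X)\,.
\]
So a localising tensor ideal is determined by its support. Each subset occurs as a support, by \eqref{eq:realisation}.

(1)$\Rightarrow$(3) An object with empty support generates an ideal with empty support, so it is zero. The ideal generated by all the $E_\fb$ has the same support as $\cat T$, so it contains $\one$.

(3)$\Rightarrow$(2) Given \eqref{eq:realisation}, it suffices to verify for each $Y$ that
\[
\ColocH(Y)=\ColocH(E_\fb\mid\fb\in\cosupph Y)\,.
\]
The inclusion $\supseteq$ is by Theorem~\ref{ith:residue}. For the other one we use the second part of Lemma~\ref{le:orthogonal}. Let $X$ be an object such that $\supph X$ is disjoint from $\cosupph Y$. For each $\fb$ one has either $\fHom(E_\fb,Y)=0$ or, by \eqref{eq:vanishing}, $X\otimes E_\fb=0$. In both cases $\fHom(E_\fb,\fHom(X,Y))=0$. Thus $\fHom(X,Y)=0$ by (3), as required.

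(2)$\Rightarrow$(3) An object with empty cosupport generates a coideal with empty cosupport, so it is zero. The coideal generated by all the $E_\fb$ has the same cosupport as $\cat T$, so it equals $\cat T$. Hence an object $X$ with empty support satisfies $\fHom(X,X)=0$, and it is zero.
\end{proof}

When these conditions hold, the proof shows that $\fHom(X,Y)=0$ whenever $\supph X$ and $\cosupph Y$ are disjoint. The converse follows from Theorem~\ref{ith:residue}. So the coideal with cosupport $U$ is $\cat L^\perp$, where $\cat L$ is the localising tensor ideal supported on the complement of $U$.

\section{Stratification and costratification}
\label{se:stratification}

In this section we prove Theorem~\ref{ith:main}. Its two cases can be treated together.

\subsection*{Support and cosupport}
Suppose given a set $P$ and for each $\fp\in P$ a nonzero object $g_\fp=e_\fp\otimes f_\fp$, subject to the following conditions:
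\begin{enumerate}[\quad\rm(i)]
\item there is a map $e_\fp\to\one$ such that $e_\fp\otimes-$ is the coreflection onto a localising tensor ideal generated by compact objects;
\item there is a map $\one\to f_\fp$ such that $f_\fp\otimes-$ is a localisation functor;
\item $g_\fp\otimes g_\fq=0$ for $\fp\ne\fq$.
\end{enumerate}

For the action of a graded-commutative noetherian ring $R$, take $e_\fp=\gam_{V(\fp)}\one$ and $f_\fp=L_{Z(\fp)}\one$, and let $P$ consist of the homogeneous primes $\fp$ with $g_\fp\ne0$; see \cite[\S\S2, 7]{BIK11} and \cite[\S8]{BIK12}. The Balmer spectrum is \emph{weakly noetherian} when each point $\fp$ is the difference $V\setminus V'$ of two Thomason subsets. In that case let $P$ be the spectrum, and let $e_\fp$ and $f_\fp$ be the idempotents of Balmer and Favi~\cite{BF} attached to $V$ and to $V'$, respectively; see \cite[\S2]{BHS}.

Set $\gam_\fp=g_\fp\otimes-$ and $\lam^\fp=\fHom(g_\fp,-)$. The essential image $\gam_\fp\cat T$ equals $\LocT(g_\fp)$, and each of its objects satisfies $X\cong\gam_\fp X$. The essential image $\lam^\fp\cat T$ is a coideal, and each of its objects satisfies $Y\cong\lam^\fp Y$. Indeed, these categories consist of the objects on which the maps in (i) and (ii) induce isomorphisms. Support and cosupport are defined by
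\[
\supp X=\{\fp\in P\mid\gam_\fp X\ne0\}\quad\text{and}\quad
\cosupp Y=\{\fp\in P\mid\lam^\fp Y\ne0\}\,.
\]
One has $\supp\gam_\fp\cat T=\{\fp\}=\cosupp\lam^\fp\cat T$. The category $\cat T$ is \emph{stratified} if support induces a bijection between the localising tensor ideals and the subsets of $P$. It is \emph{costratified} if cosupport induces a bijection between the coideals and the subsets of $P$.

\subsection*{Minimality}
A nonzero localising tensor ideal, or coideal, is \emph{minimal} if it is generated by each of its nonzero objects. The result below requires no hypothesis at the other points of $P$.

\begin{theorem}
\label{th:minimal}
For each $\fp$ in $P$, the localising tensor ideal $\gam_\fp\cat T$ is minimal if and only if the coideal $\lam^\fp\cat T$ is minimal. In that case there is a homological prime $\fb$ such that
\[
\gam_\fp\cat T=\LocT(E_\fb)\qquad\text{and}\qquad\lam^\fp\cat T=\ColocH(E_\fb)\,.
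\]
\end{theorem}

\begin{proof}
We first find a homological prime $\fb$ with $E_\fb$ in $\gam_\fp\cat T$. Since $e_\fp\otimes f_\fp\ne0$, there is a compact object $C$ in the ideal from (i) such that $C\otimes f_\fp\ne0$. Set
\[
A=\fHom(C,C)\otimes f_\fp\,.
\]
This is a tensor product of weak rings, and hence a weak ring. It is in $\gam_\fp\cat T$, and it is nonzero because $C\otimes f_\fp$ is a direct summand of $A\otimes C$. By Lemma~\ref{le:unit} there is a prime $\fb$ in $\supph A$. Theorem~\ref{ith:residue} shows that $E=E_\fb$ is in $\LocT(A)$, and so in $\gam_\fp\cat T$.

Suppose $\gam_\fp\cat T$ is minimal, so that $\gam_\fp\cat T=\LocT(E)$. We claim that
\begin{equation}
\label{eq:generation}
\lam^\fp\cat T\subseteq\ColocH(E)\,.
\end{equation}
Let $X$ be an object with $\fHom(X,E)=0$. If $\gam_\fp X$ were nonzero, minimality would give $E\in\LocT(\gam_\fp X)\subseteq\LocT(X)$, contradicting Theorem~\ref{ith:residue}. Thus $\gam_\fp X=0$, and for each $Y$ one has
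\[
\fHom(X,\lam^\fp Y)\cong\fHom(\gam_\fp X,Y)=0\,.
\]
Now \eqref{eq:generation} follows from Lemma~\ref{le:orthogonal}, since $E$ is pure-injective.

Let $Y$ be a nonzero object in $\lam^\fp\cat T$. Then $\fHom(g_\fp,Y)\ne0$. As $g_\fp$ is in $\LocT(E)$, one gets $\fHom(E,Y)\ne0$. So $E$ is in $\ColocH(Y)$, by Theorem~\ref{ith:residue}. Together with \eqref{eq:generation} this gives
\[
\lam^\fp\cat T\subseteq\ColocH(E)\subseteq\ColocH(Y)\subseteq\lam^\fp\cat T\,.
\]
Hence $\lam^\fp\cat T$ is minimal, and it is generated by $E$.

The converse is known from \cite{BIK12,BCHS}, and the argument is short. Suppose $\lam^\fp\cat T$ is minimal and let $X$ be a nonzero object in $\gam_\fp\cat T$. The objects $Z$ in $\lam^\fp\cat T$ with $\fHom(X,Z)=0$ form a coideal. It does not contain $\lam^\fp X$, because $\fHom(X,\lam^\fp X)\cong\fHom(X,X)$, so it is zero. If $\fHom(X,Y)=0$, then $\lam^\fp Y$ belongs to this coideal, and therefore $\fHom(g_\fp,Y)=0$. Thus $g_\fp$ is in $\LocT(X)$, by Lemma~\ref{le:orthogonal}.
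\end{proof}

\subsection*{From local to global}
Consider the condition
\begin{equation}
\label{eq:local-global}
\one\in\LocT(g_\fp\mid\fp\in P)\,.
\end{equation}
By Lemma~\ref{le:orthogonal} it holds if and only if each nonzero object has nonempty cosupport. The next lemma is standard; see \cite{BIK11,BIK12,BHS,BCHS}. It also shows that our definitions agree with the ones in those papers.

\begin{lemma}
\label{le:criterion}
The category $\cat T$ is stratified if and only if \eqref{eq:local-global} holds and each $\gam_\fp\cat T$ is minimal. It is costratified if and only if \eqref{eq:local-global} holds and each $\lam^\fp\cat T$ is minimal.
\end{lemma}

\begin{proof}
If $\cat T$ is stratified, then \eqref{eq:local-global} holds because the ideal in question has support $P$. If $\cat T$ is costratified, it holds because only the zero coideal has empty cosupport. In either case the subcategory that corresponds to a single point is minimal.

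Conversely, assume \eqref{eq:local-global}. Tensoring with $X$ shows that $\LocT(X)$ is generated by the objects $\gam_\fp X$. Similarly, $\ColocH(Y)$ is generated by the objects $\lam^\fp Y$. Indeed, the objects $X$ such that $\fHom(X,Y)$ is in $\ColocH(\lam^\fp Y\mid\fp\in P)$ form a localising tensor ideal. It contains each $g_\fp$, and hence also $\one$.

So when each $\gam_\fp\cat T$ is minimal, a localising tensor ideal $\cat L$ is generated by the $\gam_\fp\cat T$ with $\fp\in\supp\cat L$. When each $\lam^\fp\cat T$ is minimal, a coideal $\cat C$ is generated by the $\lam^\fp\cat T$ with $\fp\in\cosupp\cat C$. Finally, for each subset $U$ of $P$, the ideal generated by the $\gam_\fp\cat T$ with $\fp\in U$ has support $U$, and the coideal generated by the corresponding $\lam^\fp\cat T$ has cosupport $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ith:main}]
The equivalence of stratification and costratification is immediate from Theorem~\ref{th:minimal} and Lemma~\ref{le:criterion}. Assume that they hold. The localising tensor ideal $\cat L$ with support $U$ is generated by the $g_\fp$ with $\fp\in U$. So $\cat L^\perp$ is the coideal with cosupport $P\setminus U$, and $\cat L\mapsto\cat L^\perp$ is a bijection.

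For each $\fp$, Theorem~\ref{th:minimal} provides a pure-injective generator of $\lam^\fp\cat T$. The product of these over a subset $U$ is pure-injective, and it generates the coideal with cosupport $U$.
\end{proof}

\section{Change of coefficients}
\label{se:fibres}

In this section $\cat T$ is called stratified if it is so in the sense of Section~\ref{se:stratification}, or if it satisfies the conditions of Theorem~\ref{ith:homological}. In either case each coideal is the right orthogonal of a localising tensor ideal. This has the following consequence, which makes no mention of support.

\begin{corollary}
\label{co:nullstellensatz}
Suppose $\cat T$ is stratified. An object $Y'$ is in $\ColocH(Y)$ if and only if $\fHom(X,Y')=0$ for each $X$ with $\fHom(X,Y)=0$.
\end{corollary}

\begin{proof}
The condition is clearly necessary. Write $\ColocH(Y)=\cat L^\perp$ for a localising tensor ideal $\cat L$. Then $\fHom(\cat L,Y)=0$, so the condition implies that $Y'$ is in $\cat L^\perp$.
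\end{proof}

\subsection*{A fibrewise criterion}
Let $F\colon\cat T\to\cat U$ be an exact tensor functor between rigidly compactly generated categories that preserves coproducts. It has a right adjoint $F_*$, which in turn has a right adjoint $F^!$. There are natural isomorphisms
\begin{equation}
\label{eq:adjoints}
F^!\fHom(X,Y)\cong\fHom(FX,F^!Y)\qquad\text{and}\qquad F_*F^!Y\cong\fHom(F_*\one,Y)\,;
\end{equation}
see \cite[\S2]{BDS}.

\begin{theorem}
\label{th:fibrewise}
Let $\cat T$ be stratified, and let $F_i\colon\cat T\to\cat U_i$ be a set of functors as above such that $\one$ is in the localising tensor ideal generated by the objects $F_{i*}\one$. For objects $Y,Y'$ in $\cat T$ the following conditions are equivalent.
\begin{enumerate}[\quad\rm(1)]
\item $Y'\in\ColocH(Y)$ in $\cat T$;
\item $F_i^!Y'\in\ColocH(F_i^!Y)$ in $\cat U_i$ for each $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
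(1)$\Rightarrow$(2) The functor $F_i^!$ is exact and preserves products. By \eqref{eq:adjoints}, the preimage of a coideal under $F_i^!$ is therefore a coideal.

(2)$\Rightarrow$(1) Let $X$ be an object with $\fHom(X,Y)=0$, and set $Z=\fHom(X,Y')$. By \eqref{eq:adjoints} one has $\fHom(F_iX,F_i^!Y)=0$. Condition (2) then gives
\[
F_i^!Z\cong\fHom(F_iX,F_i^!Y')=0\,.
\]
Hence $\fHom(F_{i*}\one,Z)=0$ for each $i$, and so $Z=0$ by hypothesis. It remains to apply Corollary~\ref{co:nullstellensatz}.
\end{proof}

\begin{example}
Let $R$ be a regular ring and $A$ a finite cocommutative Hopf $R$-algebra. The homotopy category $\KProj A$ is rigidly compactly generated, by \cite[\S4]{BIKP22}. It is stratified by $\Ext^*_A(R,R)$; this is \cite[Theorem~A]{BBIKP}, which removes the cohomological hypotheses imposed in \cite{BIKP22}. Theorem~\ref{ith:main} thus recovers the costratification proved in \cite{BBIKP}, with no further input from representation theory.

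For $\fp$ in $\Spec R$ let $F_\fp$ be the functor $-\otimes_Rk(\fp)$. The fibrewise criterion in \cite[\S4]{BIKP22} states that $X$ is in $\LocT(Y)$ if and only if $F_\fp X$ is in $\LocT(F_\fp Y)$ for each $\fp$. Since $\one$ is a direct summand of $F_\fp F_{\fp*}\one$, it follows that $\one$ is in the localising tensor ideal generated by the $F_{\fp*}\one$. So Theorem~\ref{th:fibrewise} applies, and membership in a coideal of $\KProj A$ can be tested over the residue fields of $R$.
\end{example}

\subsection*{Further examples}
Theorem~\ref{ith:main} applies to any category that is known to be stratified, however that was proved. We mention two instances.

\begin{example}
Let $A$ be a commutative ring spectrum such that $\pi_*A$ is noetherian. The unit generates the category of $A$-modules, so each colocalising subcategory is a coideal. Thus the colocalising subcategories are classified by the sets of homogeneous primes of $\pi_*A$ whenever the localising subcategories are. By \cite[Theorems~A and~B]{BCHV}, this covers the mod $p$ cochains on the classifying space of a Kac--Moody group, and on a connected $H$-space with noetherian mod $p$ cohomology. Among the latter is the $3$-connected cover of $S^3$, for which costratification was left open in \cite{BCHV}.
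\end{example}

\begin{example}
Balmer and Gallauer~\cite{BG} prove that the derived category of permutation modules of a finite group over a field is stratified by its Balmer spectrum. Hence its coideals correspond to the subsets of that spectrum.
\end{example}

\begin{chunk}
\label{ch:no-tensor}
In \cite{BIK11,BIK12}, stratification and costratification are also defined for a compactly generated triangulated category with a ring action but no tensor product. This is the natural setting for finite projective algebras acted on by their Hochschild cohomology, as suggested in \cite{BIKP22}. Theorem~\ref{ith:pure} remains available there. Suppose $\gam_\fp\cat T$ is a minimal localising subcategory and $E$ is a nonzero pure-injective object in $\lam^\fp\cat T$. By adjunction and minimality, ${}^\perp E$ is the kernel of $\gam_\fp$, so $\Coloc(E)=\lam^\fp\cat T$. Thus $\lam^\fp\cat T$ is minimal as soon as each of its nonzero colocalising subcategories contains a nonzero pure-injective object. Our construction of such an object uses the tensor product, and we do not know a replacement for it.
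\end{chunk}

\end{document}
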